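\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{stmaryrd}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\w}{\mathbf w}
\newcommand{\ub}{\mathbf u}
\newcommand{\vb}{\mathbf v}
\newcommand{\ua}{{\underline a}}
\newcommand{\pa}{\mathfrak a}
\newcommand{\pb}{\mathfrak b}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\pq}{{\mathfrak q}}
\newcommand{\pr}{{\mathfrak r}}
\newcommand{\pn}{\mathfrak n}
\newcommand{\mm}{\mathfrak m}
\newcommand{\lb}{\llbracket}
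\newcommand{\rb}{\rrbracket}
\newcommand{\nl}{\{\!\{}
\newcommand{\nr}{\}\!\}}
\newcommand{\lgw}{\longrightarrow}
\newcommand{\wdh}{\widehat}
\newcommand{\wdt}{\widetilde}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\het}{\operatorname{ht}}
\newcommand{\Gr}{\operatorname{r}}
\newcommand{\Fr}{\operatorname{r}^{\mathcal F}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the semicoherence of sub-Pfaffian sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that closed restricted sub-Pfaffian sets, and more generally closed sets defined by restricted Noetherian functions, are formally semicoherent. As a Corollary, Glaeser's composite function Theorem holds for every proper analytic map onto such a set, with no condition on ranks. We also prove, for Noetherian maps and matrices, the conjecture of Bierstone and Milman on relations among analytic functions, which is known to fail for general analytic data.
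\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

The image of an analytic map is in general not coherent, and a basic problem of subanalytic geometry is to decide how much of coherence remains. Bierstone and Milman \cite{BM98} showed that one substitute, \emph{formal semicoherence}, governs the behavior of $\mathcal C^\infty$ functions on a closed subanalytic set. An example of Paw\l ucki \cite{Paw} shows that it may fail. We prove that it never fails for sets described by restricted solutions of polynomial differential equations, in particular for restricted sub-Pfaffian sets, see Theorem \ref{thm:main}. We then extend the result from ideals to modules of formal relations, see Theorem \ref{thm:modules}, which provides a solvability criterion for systems of equations involving both composition and division.

\bigskip

Let $\K=\R$ or $\CC$, and let $U\subset\K^m$ be a connected open set. A \emph{Noetherian chain} on $U$ is a tuple $f=(f_1,\ldots,f_\nu)$ of analytic functions such that
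\begin{equation}\label{eq:chain}
\frac{\partial f_j}{\partial z_i}(z)=F_{ij}(z,f(z)),\qquad 1\leq i\leq m,\quad 1\leq j\leq \nu,
\end{equation}
for some polynomials $F_{ij}$. The elements of the algebra $\K[z,f]$, which is closed under differentiation, are called \emph{Noetherian functions}. Khovanskii's \emph{Pfaffian} functions correspond to triangular systems \eqref{eq:chain}, see \cite{Kh,GV}. Locally, the Nash functions, the exponential, the trigonometric functions and the elliptic functions are Noetherian.

A set $Y\subset U\subset\R^m$ is \emph{restricted semi-Noetherian} if it is relatively compact in $U$ and is a finite union of sets $\{h=0,\ g_1>0,\ldots,g_k>0\}$, where $h$ and the $g_i$ are Noetherian on $U$. A finite union of linear projections of such sets is \emph{restricted sub-Noetherian}, or \emph{restricted sub-Pfaffian} if the chains are Pfaffian. We say that $X\subset\R^n$ is \emph{locally sub-Noetherian} if each of its germs is the germ of a restricted sub-Noetherian set.

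Let $X\subset \R^n$ be a closed subanalytic set and let $b\in X$. The \emph{formal local ideal} $\FF_b(X)\subset\R\lb x-b\rb$ consists of the series vanishing on every analytic arc in $X$ issued from $b$. The set $X$ is \emph{(formally) semicoherent} \cite[Definition 1.2]{BM98} if it has a locally finite subanalytic stratification such that, near each point of the closure of a stratum $\Sigma$, the ideals $\FF_b(X)$, $b\in\Sigma$, are generated by finitely many series $\sum_\alpha G_{j,\alpha}(b)(x-b)^\alpha$ whose coefficients are analytic and subanalytic functions on $\Sigma$. Our main result is:

\begin{theorem}[Semicoherence Theorem]\label{thm:main}
Every closed locally sub-Noetherian subset of $\R^n$ is semicoherent. In particular, every closed restricted sub-Pfaffian set is semicoherent.
\end{theorem}

The proof is given in \S\ref{sec:Proof}. As far as we know, the question for restricted sub-Pfaffian sets goes back to the survey \cite{BM00} of Bierstone and Milman, where o-minimality is compared with algebraic notions of tameness. Semicoherence was known for Nash subanalytic sets, that is, for images of proper maps which are regular in the sense of Gabrielov, and for formally Nash sets \cite{BM82,BM87,BM98,ABM}. Restricted sub-Pfaffian sets need not be of this kind, as is shown by the image of a square under Osgood's map $(u,v)\mapsto(u,uv,uve^v)$. By Gabrielov's Theorem of the complement \cite{Ga96}, the restricted sub-Noetherian sets are the bounded sets of an o-minimal structure. Theorem \ref{thm:main} shows that all closed sets of this structure are semicoherent, although the structure contains Osgood's example.

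Combining Theorem \ref{thm:main} with \cite[Theorems 1.13 and 1.23]{BM98} and \cite[Corollary 1.5]{BMP}, which show that semicoherent sets have the three properties below, we extend the composite function Theorems of Glaeser \cite{Gl} and of Bierstone and Milman \cite{BM82} to our setting:

\begin{corollary}[Composite function Theorem]\label{cor:composite}
Let $X\subset\R^n$ be a closed locally sub-Noetherian set.
\begin{enumerate}[label=\roman*)]
\item Let $\phi:M\lgw\R^n$ be any proper real analytic map with image $X$, and let $F\in\mathcal C^\infty(M)$. Suppose that for every $b\in X$ there is $G\in\R\lb x-b\rb$ such that $\wdh F_a=G\circ\wdh\phi_a$ for all $a\in\phi^{-1}(b)$. Then $F=g\circ\phi$ for some $g\in\mathcal C^\infty(\R^n)$.
\item A function on $X$ which has a $\mathcal C^k$ extension to $\R^n$ for every $k\in\N$ has a $\mathcal C^\infty$ extension.
\item The restriction map $\mathcal C^\infty(\R^n)\lgw\mathcal C^\infty(X)$ has a continuous linear section.
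\end{enumerate}
\end{corollary}

Here $\wdh F_a$ denotes the Taylor series of $F$ at $a$. Let us turn to modules. Let $M$ be a $\K$-analytic manifold, let $\phi:M\lgw\K^n$ be an analytic map, and let $A$ and $B$ be matrices of analytic functions on $M$, of sizes $p\times q$ and $p\times r$. For $s\geq1$, we denote by $M^s_\phi$ the set of $\ua=(a^1,\ldots,a^s)\in M^s$ whose entries have a common image $b$ under $\phi$. We define the modules of \emph{formal relations} and of \emph{relations of order $l$} at $\ua$:
\begin{equation}\label{eq:relations}
\begin{aligned}
\RR_\ua&:=\bigl\{G\in\K\lb x-b\rb^q\mid \forall i,\ \wdh A_{a^i}\cdot(G\circ\wdh\phi_{a^i})\in\Ima\wdh B_{a^i}\bigr\},\\
\RR^l_\ua&:=\bigl\{G\in\K\lb x-b\rb^q\mid \forall i,\ \wdh A_{a^i}\cdot(G\circ\wdh\phi_{a^i})\in\Ima\wdh B_{a^i}+\mm_{a^i}^{l+1}\wdh\OO_{a^i}^{\,p}\bigr\}.
\end{aligned}
\end{equation}
We say that $(\phi,A,B)$ satisfies a \emph{uniform Chevalley estimate} if, for every $s$, every compact set $K\subset M^s_\phi$ and every $k\in\N$, there is $l\in\N$ such that
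\begin{equation}\label{eq:Chevalley}
\forall\ua\in K,\qquad \RR^l_\ua\subset\RR_\ua+(x-b)^{k+1}\K\lb x-b\rb^q.
\end{equation}
By \cite[Theorem A]{BM87}, this is equivalent to the upper semicontinuity, for the analytic Zariski topology of each $M^s_\phi$, of the Hilbert--Samuel function of $\K\lb x-b\rb^q/\RR_\ua$. Bierstone and Milman conjectured in \cite{BM87} that these conditions always hold. They proved it for algebraic data, for regular maps with $A=1$ and $B=0$, and for locally finite maps. Paw\l ucki's example disproves the general conjecture. We say that $(\phi,A,B)$ is \emph{locally Noetherian} if $M$ is covered by charts in which the entries of $\phi$, $A$ and $B$ are Noetherian functions.

\begin{theorem}[Relations among Noetherian functions]\label{thm:modules}
The conjecture of Bierstone and Milman holds for every locally Noetherian triple $(\phi,A,B)$, that is, such a triple satisfies a uniform Chevalley estimate.
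\end{theorem}

This is proved in \S\ref{sec:Modules}. When $\K=\R$ and $\phi$ is proper, a uniform Chevalley estimate implies the following solvability criterion \cite[Theorem D and Chapter II]{BM87}:

\begin{corollary}\label{cor:equations}
Let $(\phi,A,B)$ be a real locally Noetherian triple with $\phi$ proper, and let $F\in\mathcal C^\infty(M)^p$. The equation
\[
F=A\cdot(g\circ\phi)+B\cdot h
\]
has a solution $g\in\mathcal C^\infty(\R^n)^q$, $h\in\mathcal C^\infty(M)^r$ if and only if, for every $b\in\phi(M)$, there is $G\in\R\lb x-b\rb^q$ such that $\wdh F_a-\wdh A_a\cdot(G\circ\wdh\phi_a)\in\Ima\wdh B_a$ for all $a\in\phi^{-1}(b)$.
\end{corollary}

\begin{remark}\label{rk:strategy}
Let us describe the proof. At the generic point of a stratum, the formal relations have meromorphic coefficients. The difficulty is that infinitely many different poles may occur. We must show that they do not, that is, that the relations are generated by \emph{Eisenstein series}. For regular morphisms, this is the rank Theorem of Belotto da Silva, Curmi and Rond \cite{BCR1}, which they apply to families of germs in \cite{BCR2}. Our maps are not regular, so we enlarge them. The graph of a Noetherian chain is a leaf of an algebraic foliation. Its Zariski closure over the ring of formal series of the target is a formal union of leaves, and we show that this union is cut out by series in the first integrals whose coefficients are \emph{constant} along the stratum. We do not need these series to converge, because constants have no poles. The projection of this union of leaves is regular and has the same formal relations as the original map, so the rank Theorem applies to it.
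\end{remark}

\section{Eisenstein series and Noetherian chains}\label{sec:Prelim}

\subsection{Eisenstein power series}\label{ssec:Eisenstein}

Let $\DD\subset\CC^d$ be a closed polydisc centered at the origin, with coordinates $t=(t_1,\ldots,t_d)$; we allow $d=0$. The ring $\Lambda$ of germs of holomorphic functions along $\DD$ is a UFD \cite{Da}. We denote by $\LL$ its fraction field, and by $\KK$ an algebraic closure of $\LL$. Bold letters stand for tuples of indeterminates. The ring of \emph{Eisenstein series} is
\[
\KK\nl\x\nr:=\bigcup_{c\in\KK}\ \bigcup_{\delta\in\Lambda\smallsetminus\{0\}}\Lambda[1/\delta]\lb\x\rb[c]\ \subset\ \KK\lb\x\rb.
\]
By a \emph{morphism} $\psi:\KK\lb\x\rb\lgw\KK\lb\ub\rb$ we mean the substitution for $\x$ of series $\psi_j(\ub)$ without constant term. It is \emph{Eisenstein} if the $\psi_j$ are. Its generic rank $\Gr(\psi)$ is the rank of its Jacobian matrix over the fraction field $\KK(\!(\ub)\!)$ of $\KK\lb\ub\rb$, and its formal rank is $\Fr(\psi):=\dim\KK\lb\x\rb/\Ker(\psi)$. One always has $\Gr(\psi)\leq\Fr(\psi)$, see \cite{Ga73} or \cite[\S2.2]{BCR1}. A submodule of $\KK\lb\x\rb^q$ is \emph{Eisenstein} if it is generated by elements of $\KK\nl\x\nr^q$.

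The rings $\KK\nl\x\nr$ form a Weierstrass family in the sense of Denef and Lipshitz \cite{DL}, by \cite[Proposition 4.9]{BCR1}. We use the following facts about them.

\begin{theorem}\label{thm:known}
\begin{enumerate}[label=\roman*)]
\item\label{known:flat} \textup{(\cite[Remark 1.3]{DL})} The rings $\KK\nl\x\nr$ are closed under composition, and are Noetherian local rings with completion $\KK\lb\x\rb$. In particular, $\KK\lb\x\rb$ is faithfully flat over $\KK\nl\x\nr$.
\item\label{known:Artin} \textup{(Artin approximation, \cite[Theorem 1.1]{DL})} If a morphism $\psi:\KK\lb\x\rb\lgw\KK\lb\ub\rb$ vanishes on an Eisenstein ideal $\pb$ then, for every $k$, there is an Eisenstein morphism which vanishes on $\pb$ and agrees with $\psi$ modulo $(\ub)^k$.
\item\label{known:rank} \textup{(Rank Theorem, \cite[Theorem 1.1, Remark 1.3 and Proposition 4.9]{BCR1})} If $\psi$ is an Eisenstein morphism and $\Gr(\psi)=\Fr(\psi)$, then $\Ker(\psi)$ is an Eisenstein ideal.
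\end{enumerate}
\end{theorem}

\begin{remark}\label{rk:flat}
By flatness, a finite intersection of Eisenstein submodules is Eisenstein. So is the preimage of an Eisenstein submodule under a matrix with entries in $\KK\nl\x\nr$.
\end{remark}

\subsection{Tangent spaces and elimination}\label{ssec:Elimination}

Let $\w=(\x,\x')$ be a tuple of $N$ indeterminates, where $\x$ has $n$ entries. We set
\[
R:=\KK\lb\w\rb,\qquad S:=\KK\lb\x\rb[\x']_{(\x,\x')}\subset R.
\]
Let $\pp$ be a prime ideal of $R$ or of $S$, with residue field $\kappa(\pp)$. For an ideal $\pa\subset\pp$, we define
\[
T_\pp(\pa):=\Bigl\{\zeta\in\kappa(\pp)^N\mid \forall G\in\pa,\ \sum_k\zeta_k\frac{\partial G}{\partial \w_k}=0\text{ in }\kappa(\pp)\Bigr\},\qquad T_\pp:=T_\pp(\pp).
\]
It is enough to test generators of $\pa$. Both rings satisfy the \emph{Jacobian criterion} \cite[Theorems 30.6 and 30.8]{Mat}:
\begin{equation}\label{eq:Jacobian}
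\dim T_\pp=N-\het(\pp).
\end{equation}
Equivalently, elements of $\pp$ are part of a regular system of parameters of the localization at $\pp$ if and only if their gradients are linearly independent over $\kappa(\pp)$.

\begin{lemma}\label{lem:param}
Let $\pq$ be a prime ideal of $R$, and set $e=\dim R/\pq$. There is a morphism $\rho:R\lgw\KK\lb\ub\rb$, where $\ub$ has $e$ entries, such that $\Ker(\rho)=\pq$ and $\Gr(\rho)=e$. For any such $\rho$, the vectors $\partial\rho/\partial\ub_i$ form a basis of $T_\pq\otimes_{\kappa(\pq)}\KK(\!(\ub)\!)$. If $\pq$ is a minimal prime of an Eisenstein ideal, then $\rho$ may be chosen Eisenstein.
\end{lemma}

\begin{proof}
Take a closed point of a resolution of singularities of $\operatorname{Spec}(R/\pq)$, see \cite{Hi}. Its local ring is regular of dimension $e$, dominates $R/\pq$, and has residue field $\KK$ and fraction field $\kappa(\pq)$. If $\ub$ is a regular system of parameters, its completion is $\KK\lb\ub\rb$, and we obtain a morphism $\rho$ with kernel $\pq$. Each $\ub_i$ is a quotient of two elements of $\rho(R)$. Hence $d\ub_i$ is a combination of the $d\rho_k$, and $\Gr(\rho)=e$. The vectors $\partial\rho/\partial\ub_i$ belong to $T_\pq\otimes\KK(\!(\ub)\!)$ by the chain rule, and they form a basis by \eqref{eq:Jacobian}.

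Suppose that $\pq$ is a minimal prime of an Eisenstein ideal $\pb$. Choose $G\notin\pq$ belonging to all the other minimal primes of $\pb$. By Theorem \ref{thm:known} \ref{known:Artin}, there is an Eisenstein morphism $\rho'$ vanishing on $\pb$ and so close to $\rho$ that $\rho'(G)\neq0$ and $\Gr(\rho')=e$. The prime ideal $\Ker(\rho')$ contains $\pb$ but not $G$, so it contains $\pq$. Since $\Fr(\rho')\geq e$, it is equal to $\pq$.
\end{proof}

The rank Theorem enters our proofs only through the next statement.

\begin{proposition}\label{prop:elimination}
Let $\pq\subset R$ be a minimal prime of an Eisenstein ideal, and set $Q=\pq\cap S$. If $\het(Q)=\het(\pq)$, then $P:=\pq\cap\KK\lb\x\rb$ is an Eisenstein ideal.
\end{proposition}

\begin{proof}
We have $T_\pq\subset T_Q\otimes\kappa(\pq)$, and equality holds by \eqref{eq:Jacobian}. Let $\pi$ be the projection onto the first $n$ coordinates. The ideal $Q$ induces a prime ideal of the polynomial ring $\kappa(P)[\x']$, of height $\het(Q)-\het(P)$, and the kernel of $\pi$ on $T_Q$ is the tangent space of that prime. By the Jacobian criterion for polynomials over a field of characteristic zero, this kernel has dimension $N-n-\het(Q)+\het(P)$. Therefore
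\[
\dim\pi(T_\pq)=\dim\pi(T_Q)=n-\het(P).
\]
Let $\rho$ be an Eisenstein morphism given by Lemma \ref{lem:param}, and let $\psi$ be its restriction to $\KK\lb\x\rb$. Then $\Ker(\psi)=P$, and the vectors $\partial\psi/\partial\ub_i$ span $\pi(T_\pq)\otimes\KK(\!(\ub)\!)$. Thus $\Gr(\psi)=n-\het(P)=\Fr(\psi)$, and Theorem \ref{thm:known} \ref{known:rank} applies.
\end{proof}

\subsection{Generic relations and Chevalley estimates}\label{ssec:Generic}

Let $\sigma$ be a holomorphic map from a neighborhood of $\DD$ to an open set $U\subset\CC^m$. Given a holomorphic function or matrix $g$ on $U$, we consider its Taylor expansion along $\sigma$:
\[
g_\sigma:=\sum_{\alpha\in\N^m}\frac{(\partial^\alpha g)\circ\sigma}{\alpha!}\,\z^\alpha,
\]
whose coefficients belong to $\Lambda$. A holomorphic map $\phi:U\lgw\CC^n$ induces the Eisenstein morphism
\[
\phi^*_\sigma:\KK\lb\x\rb\lgw\KK\lb\z\rb,\qquad \x\longmapsto\phi_\sigma-\phi\circ\sigma.
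\]
The module of \emph{generic relations} of a triple $(\phi,A,B)$ along $\sigma$ is
\[
\RR_\sigma:=\bigl\{G\in\KK\lb\x\rb^q\mid A_\sigma\cdot\phi^*_\sigma(G)\in B_\sigma\cdot\KK\lb\z\rb^r\bigr\}.
\]
Real analytic data given in a chart are always extended to a complex neighborhood of the point under consideration.

The following criterion combines the linear algebra of \cite[\S8]{BM87}, cf. \cite[\S3]{ABM}, with the specialization of Eisenstein series used in \cite[Theorem 3.5]{BCR2}.

\begin{proposition}\label{prop:criterion}
Let $(\phi,A,B)$ be an analytic triple on $M$. Suppose that every $a\in M$ has a chart with the following property: for every holomorphic germ $\sigma:(\CC^d,0)\lgw(\CC^m,a)$ and every sufficiently small $\DD$, the module $\RR_\sigma$ is Eisenstein. Then $(\phi,A,B)$ satisfies a uniform Chevalley estimate.
\end{proposition}

\begin{proof}
Fix $s$ and $k$, and denote by $\pi_k$ the truncation at degree $k$. Condition \eqref{eq:Chevalley} reads $\pi_k\RR^l_\ua=\pi_k\RR_\ua$. It persists when $l$ increases, and in the real case it may be checked with complex coefficients. After enlarging $K$, we may assume that it is a compact subanalytic subset of the real manifold underlying $M^s$, contained in $M^s_\phi$. We argue by induction on $\dim K$, the empty set being trivial.

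By the uniformization Theorem \cite[Theorem 0.1]{BM88} and by compactness, $K$ is a finite union of sets $\sigma(\DD\cap\R^d)$, where $d\leq\dim K$ and $\sigma=(\sigma^1,\ldots,\sigma^s)$ is real analytic. We may assume that each $\sigma^i$, read in the given chart at $\sigma^i(0)$, extends holomorphically near $\DD$, and that $\RR_{\sigma^i}$ is Eisenstein. Fix one such $\sigma$. By Remark \ref{rk:flat}, $\RR:=\bigcap_i\RR_{\sigma^i}$ is Eisenstein. It is the set of $G$ for which the linear system
\begin{equation}\label{eq:system}
A_{\sigma^i}\cdot\phi^*_{\sigma^i}(G)=B_{\sigma^i}\cdot H^i,\qquad i=1,\ldots,s,
\end{equation}
has a solution $(H^1,\ldots,H^s)$. Define $\RR^l$ in the same way, with \eqref{eq:system} taken modulo $(\z)^{l+1}$. The modules $\RR^l$ decrease, and their intersection is $\RR$ by Krull's Theorem. By Chevalley's Lemma, see \cite{Ch} and \cite[Lemma 8.2.2]{BM87}, there is $l\geq k$ such that $\pi_k\RR^l=\pi_k\RR$. Let $e$ be the dimension of this $\KK$-vector space.

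Modulo $(\z)^{l+1}$, the system \eqref{eq:system} is a finite linear system over $\Lambda$ in the coefficients of degree at most $l$ of $G$ and of the $H^i$. The dimension of $\pi_k\RR^l$ is determined by the ranks of its matrix and of one submatrix. Hence there is a nonzero $\delta\in\Lambda$ such that, for $t\in\DD\cap\R^d$,
\begin{equation}\label{eq:upper}
\delta(t)\neq0\ \Longrightarrow\ \dim\pi_k\RR^l_{\sigma(t)}=e.
\end{equation}

Next, let $G\in\RR$ be an Eisenstein vector. By faithful flatness, the $H^i$ in \eqref{eq:system} may be chosen Eisenstein. After replacing $\delta$ by a nonzero multiple, we can write $(G,H)$ as a finite sum $\sum_\mu c_\mu(G_\mu,H_\mu)$, where the $c_\mu\in\KK$ are linearly independent over $\LL$, and $G_\mu$, $H_\mu$ have coefficients in $\Lambda[1/\delta]$. Each $(G_\mu,H_\mu)$ solves \eqref{eq:system}, because the system is defined over $\Lambda$. We apply this to finitely many Eisenstein generators of $\RR$, and multiply the resulting solutions by monomials in $\x$. We obtain $e$ solutions of \eqref{eq:system} over $\Lambda[1/\delta]$ whose truncations $\pi_kG$ are linearly independent. They can be evaluated at every $t$ with $\delta(t)\neq0$. After a further change of $\delta$, the evaluated truncations remain independent, so that
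\begin{equation}\label{eq:lower}
\delta(t)\neq0\ \Longrightarrow\ \dim\pi_k\RR_{\sigma(t)}\geq e.
\end{equation}
Since $\RR_\ua\subset\RR^l_\ua$, \eqref{eq:upper} and \eqref{eq:lower} give $\pi_k\RR^l_{\sigma(t)}=\pi_k\RR_{\sigma(t)}$ whenever $\delta(t)\neq0$. The remaining set $\sigma(\DD\cap\R^d\cap\{\delta=0\})$ is compact, subanalytic and of dimension less than $d$, and the induction hypothesis applies to it.
\end{proof}

\subsection{First integrals of Noetherian chains}\label{ssec:Integrals}

Let $f$ be a Noetherian chain on $U\subset\CC^m$ satisfying \eqref{eq:chain}. On $\CC^{m+\nu}$, with coordinates $w=(z,y)$, we consider
\[
D_i:=\frac{\partial}{\partial z_i}+\sum_jF_{ij}(z,y)\frac{\partial}{\partial y_j},\qquad I_f:=\{H\in\CC[w]\mid H(z,f(z))\equiv0\}.
\]
For every polynomial $H$, we have $(D_iH)(z,f)=\partial_{z_i}\bigl(H(z,f)\bigr)$. Hence the $D_i$ preserve $I_f$, and they commute modulo $I_f$.

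\begin{lemma}\label{lem:integrals}
Every point $w^0=(z^0,f(z^0))$ has an open neighborhood $\Omega\subset U\times\CC^\nu$ on which there are holomorphic functions $\tau_1,\ldots,\tau_\nu$ such that:
\begin{enumerate}[label=\alph*)]
\item\label{int:a} the $\tau_j$ generate the same ideal of $\OO(\Omega)$ as the functions $y_j-f_j(z)$;
\item\label{int:b} $D_i\tau_j\in I_f\,\OO(\Omega)$ for all $i$ and $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D^\alpha=D_1^{\alpha_1}\cdots D_m^{\alpha_m}$. Cauchy's inequalities give $|D^\alpha y_j|\leq C^{|\alpha|+1}|\alpha|!$ on a fixed neighborhood of $w^0$, so the series
\[
\tau_j:=\sum_{\alpha\in\N^m}\frac{(z^0-z)^\alpha}{\alpha!}\,D^\alpha y_j-f_j(z^0)
\]
converge near $w^0$. They vanish on the graph of $f$ by Taylor's formula, and $\tau(z^0,y)=y-f(z^0)$. This gives \ref{int:a} for $\Omega$ small. Since $D_iD^\alpha y_j\equiv D^{\alpha+e_i}y_j$ modulo $I_f$, where $e_i$ is the $i$-th unit vector, the series $D_i\tau_j$ telescopes modulo $I_f$. Thus $D_i\tau_j\in I_f\OO_{w^0}+\mm_{w^0}^k$ for every $k$. Krull's Theorem gives \ref{int:b} after shrinking $\Omega$.
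\end{proof}

\begin{definition}\label{def:adapted}
A holomorphic map $\sigma$ from a neighborhood of $\DD$ to $U$ is \emph{adapted} to $f$ if $(\sigma,f\circ\sigma)(\DD)$ is contained in an open set $\Omega\subset U\times\CC^\nu$ carrying functions $\tau_j$ which satisfy \ref{int:a} and \ref{int:b}. In this case, an \emph{N-prime} is a minimal prime of an ideal of $\KK\lb\z\rb$ generated by series $h_\sigma$ with $h\in\CC[z,f]$. In particular, $(0)$ is an N-prime.
\end{definition}

\begin{remark}\label{rk:adapted}
By Lemma \ref{lem:integrals}, every germ $\sigma$ is adapted when $\DD$ is small enough. The next two operations preserve adaptedness with no further shrinking of $\DD$.
\begin{enumerate}
\item We may append to the chain a function $f_{\nu+1}=H(z,f)$, where $H$ is a polynomial. Indeed, take $F_{i,\nu+1}=D_iH$, the open set $\Omega\times\CC$, and $\tau_{\nu+1}=y_{\nu+1}-H$.
\item We may replace $U$ by $U\times\CC$ and $\sigma$ by $(\sigma,0)$, keeping the same $f$ and $\tau$.
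\end{enumerate}
\end{remark}

\section{Proof of the semicoherence Theorem}\label{sec:Proof}

\subsection{Reduction of Theorem \ref{thm:main} to Theorem \ref{thm:red}}

We first show that Theorem \ref{thm:main} is a consequence of the following result, in which there is no hypothesis on ranks.

\begin{theorem}\label{thm:red}
Let $\sigma$ be adapted to a Noetherian chain $f$ on $U\subset\CC^m$, let $\phi:U\lgw\CC^n$ be a map with components in $\CC[z,f]$, and let $\pp_0\subset\KK\lb\z\rb$ be an N-prime. Then $(\phi^*_\sigma)^{-1}(\pp_0)$ is an Eisenstein ideal of $\KK\lb\x\rb$.
\end{theorem}

The uniformization Theorem does not provide Noetherian maps, and this is the reason for allowing $\pp_0\neq(0)$. The next Lemma gives what we need instead. The argument with Jacobian minors is the one used to stratify such sets, cf. \cite{Ga96,GV}.

\begin{lemma}\label{lem:uniformization}
Let $Y\subset U\subset\R^m$ be a restricted semi-Noetherian set, defined with a chain $f$. There are a compact analytic manifold $M$ and an analytic map $\rho:M\lgw U$ with image $\overline Y$ such that, on each connected component $M_0$ of $M$, of dimension $e$:
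\begin{enumerate}[label=\roman*)]
\item $\rho$ has generic rank $e$;
\item there are $h_1,\ldots,h_{m-e}\in\R[z,f]$ and a minor $\Delta$ of order $m-e$ of their Jacobian matrix such that $h_i\circ\rho\equiv0$ and $\Delta\circ\rho\not\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_e$ be the set of points of $Y$ near which $Y$ is an analytic submanifold of dimension $e$. These sets are subanalytic, and their union is dense in $Y$, see \cite[\S7]{BM88}. By \cite[Theorem 0.1]{BM88}, each nonempty $\overline{Y_e}$ is the image of a compact analytic manifold of dimension $e$. The components on which the generic rank is less than $e$ have nowhere dense images in $\overline{Y_e}$, so they can be discarded. Taking the disjoint union over $e$, we obtain $\rho$ satisfying i).

Fix $M_0$. Since $\dim(\overline{Y_e}\smallsetminus Y_e)<e$, the map $\rho$ sends some connected open subset of $M_0$ isomorphically onto a nonempty open subset $O$ of $Y_e$. After shrinking $O$, all the functions in the description of $Y$ have constant sign on $O$. Then $O$ lies in one of the sets $\{h=0,\ g_1>0,\ldots,g_k>0\}\subset Y$. As $O$ is open in $Y$, it coincides with $\{h=0\}$ near each of its points. Let $J\subset\R[z,f]$ be the ideal of functions vanishing on $O$, or equivalently on $\rho(M_0)$. It contains $h$, so its zero set also coincides with $O$ near each point of $O$.

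Let $c$ be the maximal rank, at points of $O$, of the differentials of the elements of $J$. Clearly $c\leq m-e$. After reordering the coordinates, there are $h_1,\ldots,h_c\in J$ and $z^*\in O$ such that $\Delta:=\det\partial(h_1,\ldots,h_c)/\partial(z_1,\ldots,z_c)$ does not vanish at $z^*$, where $\Delta=1$ if $c=0$. The vector fields
\[
\eta_i:g\longmapsto\det\frac{\partial(h_1,\ldots,h_c,g)}{\partial(z_1,\ldots,z_c,z_i)},\qquad c<i\leq m,
\]
are independent at $z^*$, and they map $J$ into $J$ by maximality of $c$. Along a trajectory of $\eta_i$, a finite set of generators of $J$ therefore satisfies a homogeneous linear differential system. So the trajectory through $z^*$ stays in $O$ for small times, and $\eta_i$ is tangent to $O$ at $z^*$. Hence $m-c\leq e$, which proves ii).
\end{proof}

We use the following part of the main Theorem of \cite{BM98}.

\begin{theorem}[{\cite[Theorem 1.13]{BM98}}]\label{thm:BM}
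A closed subanalytic set $X\subset\R^n$ is semicoherent if and only if, for every compact $K\subset X$ and every $k\in\N$, there is $l\geq k$ with the following property: if $b\in K$ and $G$ is a polynomial such that $G(x)=O(|x-b|^{l+1})$ as $x\to b$ in $X$, then $G\in\FF_b(X)+(x-b)^{k+1}$.
\end{theorem}

\begin{proof}[Reduction of Theorem \ref{thm:main} to Theorem \ref{thm:red}]
The condition of Theorem \ref{thm:BM} is local on $X$. Since $X$ is closed, it coincides near each point with the closure of a restricted sub-Noetherian set. By Lemma \ref{lem:uniformization}, we may thus assume that $X=\psi(M)$, where $M$ is compact and, on each component $M_0$, we have $\psi=\phi\circ\rho$ with $\phi$ linear and $\rho$ as in the Lemma.

Let us check that the triple $(\psi,1,0)$ satisfies the hypothesis of Proposition \ref{prop:criterion}. Take any chart at a point $a\in M_0$, and a germ $\sigma:(\CC^d,0)\lgw(\CC^e,a)$. Since $\rho(a)\in U$, the chain $f$ extends to a complex Noetherian chain near $\rho(a)$, and $\sigma':=\rho\circ\sigma$ is adapted to it when $\DD$ is small. Let $\pp_0$ be the kernel of $\rho^*_\sigma:\KK\lb\z\rb\lgw\KK\lb\ub\rb$. We have $\rho^*_\sigma(g_{\sigma'})=(g\circ\rho)_\sigma$ for every $g\in\CC[z,f]$. Moreover, a nonzero analytic function on $M_0$ has a nonzero expansion along $\sigma$, as we see by setting $t=0$. Therefore Lemma \ref{lem:uniformization} gives
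\[
\Gr(\rho^*_\sigma)=e,\qquad (h_i)_{\sigma'}\in\pp_0,\qquad \Delta_{\sigma'}\notin\pp_0.
\]
The first relation implies that $\het(\pp_0)\leq m-e$. The other two imply that the $m-e$ series $(h_i)_{\sigma'}$ are part of a regular system of parameters of $\KK\lb\z\rb_{\pp_0}$. So they form a full system, and $\pp_0$ is an N-prime. By Theorem \ref{thm:red}, the ideal $\Ker(\psi^*_\sigma)=(\phi^*_{\sigma'})^{-1}(\pp_0)$ is Eisenstein, as required.

Thus $(\psi,1,0)$ satisfies a uniform Chevalley estimate. Recall that $\FF_b(X)$ is the intersection of the ideals $\RR_a$ for $a\in\psi^{-1}(b)$, and that $\RR_a$ depends only on the connected component of the fiber containing $a$, see \cite[Lemma 5.1 and \S6]{BM98} or \cite[\S3]{ABM}. Let $s$ be a bound on the number of connected components of the fibers of $\psi$. For every $b\in X$, there is then $\ua\in M^s_\psi$ over $b$ with $\RR_\ua=\FF_b(X)$. Given $k$, choose $l\geq k$ satisfying \eqref{eq:Chevalley} on the compact set $M^s_\psi$. If $G(x)=O(|x-b|^{l+1})$ on $X$, then $G\circ\psi$ vanishes to order at least $l+1$ at every $a^i$. Hence $G\in\RR^l_\ua\subset\FF_b(X)+(x-b)^{k+1}$, and we conclude by Theorem \ref{thm:BM}.
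\end{proof}

\subsection{Proof of Theorem \ref{thm:red}}\label{ssec:Core}

By Remark \ref{rk:adapted}(1), we may assume that the components of $\phi$ are $f_1,\ldots,f_n$. We use the notation of \S\ref{ssec:Elimination} with $\w=(\z,\y)$ and $N=m+\nu$, where $\x$ consists of the first $n$ entries of $\y$, and $\x'$ of all the other entries of $\w$. We divide the proof into five steps.

\medskip
\noindent
$(1)$ \emph{Passing to the graph of the chain.} Set $\gamma=(\sigma,f\circ\sigma)\in\Lambda^N$. For $g\in\OO(\Omega)$, we denote by $\wdt g\in\Lambda\lb\w\rb$ the expansion of $g$ along $\gamma$. Consider the surjective morphism
\[
\varepsilon:R\lgw\KK\lb\z\rb,\qquad \z\longmapsto\z,\quad \y\longmapsto f_\sigma-f\circ\sigma.
\]
It extends $\phi^*_\sigma$, and $\varepsilon(\wdt H)=H(z,f)_\sigma$ for every polynomial $H$. Its kernel is generated by the expansions of the $y_j-f_j(z)$, hence by the $\wdt\tau_j$. In particular, the $\wdt\tau_j$ have no constant term. We set
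\[
\pp:=\varepsilon^{-1}(\pp_0),\qquad I:=\{H\in\CC[w]\mid\wdt H\in\pp\},\qquad \pa:=(\wdt I,\wdt\tau_1,\ldots,\wdt\tau_\nu)R,
\]
where $\wdt I=\{\wdt H\mid H\in I\}$. The ideal $I$ is prime and contains $I_f$. Since $\pp_0$ is an N-prime, $\pp$ is a minimal prime of $\pa$. We have to prove that $\pp\cap\KK\lb\x\rb$ is Eisenstein.

\medskip
\noindent
$(2)$ \emph{Two families of derivations.} Let $\Xi$ be the set of vector fields $\xi=\sum_ic_iD_i$, with $c_i\in\CC[w]$, such that $\xi(I)\subset I$. Expanding the coefficients of $\xi$ along $\gamma$, we obtain a $\KK$-derivation $\wdt\xi$ of $R$ with coefficients in $\Lambda[\w]$, such that $\wdt\xi(\wdt g)=\wdt{\xi g}$ for $g\in\OO(\Omega)$.

Next, $\partial/\partial t_i$ extends uniquely from $\Lambda$ to $\KK$, and it acts on $R$ coefficient by coefficient. We set
\[
\nabla_i:=\frac{\partial}{\partial t_i}-\sum_{k=1}^N\frac{\partial\gamma_k}{\partial t_i}\,\frac{\partial}{\partial\w_k},\qquad i=1,\ldots,d.
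\]
Since $\wdt g=g(\gamma(t)+\w)$, we have $\nabla_i\wdt g=0$ for every $g\in\OO(\Omega)$.

Let $\mathcal D$ be the set of all the $\wdt\xi$ and $\nabla_i$. Every element of $\mathcal D$ preserves the subring $S$. For the $\wdt\xi$, this holds because their coefficients are polynomials, which is the essential use of \eqref{eq:chain}. By Lemma \ref{lem:integrals} \ref{int:b} and the inclusion $I_f\subset I$, we also have
\begin{equation}\label{eq:invariance}
\forall\partial\in\mathcal D,\qquad \partial(\wdt I)\subset\wdt I\quad\text{and}\quad\partial\wdt\tau_j\in\wdt IR.
\end{equation}
So $\mathcal D$ preserves $\pa$. In a $\Q$-algebra, a derivation which preserves an ideal preserves its radical, cf. \cite{Se}. As $\pp R_\pp$ is the radical of $\pa R_\pp$, it follows that $\mathcal D$ preserves $\pp$, and acts on $\kappa(\pp)$.

\medskip
\noindent
$(3)$ \emph{We claim that $\pa R_\pp=\pp R_\pp$, and that every element of $\kappa(\pp)$ annihilated by $\mathcal D$ is a complex number.} By \eqref{eq:chain}, the space $T_\pp(\Ker\varepsilon)$ has as a basis the classes of $\wdt D_1,\ldots,\wdt D_m$. Therefore $T_\pp(\pa)$ consists of the vectors $\sum_ic_i\wdt D_i$, with $c_i\in\kappa(\pp)$, such that
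\[
\forall H\in I,\qquad\sum_ic_i\,\wdt{D_iH}=0\ \text{ in }\kappa(\pp).
\]
This linear system has its coefficients in the subring $\CC[w]/I$ of $\kappa(\pp)$. Its space of solutions is thus spanned by solutions with entries in this subring. In other words, $T_\pp(\pa)$ is spanned by the $\wdt\xi$, $\xi\in\Xi$. These derivations preserve $\pp$, so $T_\pp(\pa)=T_\pp$. By the Jacobian criterion, $\pa$ contains a regular system of parameters of $R_\pp$, which proves the first assertion.

Now let $\lambda\in\kappa(\pp)$ be annihilated by $\mathcal D$, and lift it to $G\in R_\pp$. Since the $\wdt\xi$ span $T_\pp$, the gradient of $G$ modulo $\pp$ vanishes on $T_\pp$. Let $\rho$ be given by Lemma \ref{lem:param} applied to $\pp$. By the chain rule, all partial derivatives of $\rho(G)\in\KK(\!(\ub)\!)$ are zero. Hence $\rho(G)\in\KK$, that is, $\lambda\in\KK$. On $\KK$, the derivation $\nabla_i$ is $\partial/\partial t_i$. Differentiating the monic minimal equation of $\lambda$ over $\LL$, we see that its coefficients are meromorphic functions with zero differential. They are complex numbers, and so is $\lambda$.

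\medskip
\noindent
$(4)$ \emph{Equations with constant coefficients.} The prime ideal $Q:=\pp\cap S$ is preserved by $\mathcal D$, and it contains $\wdt I$. By the Jacobian criterion in $S$, the ideal $QS_Q$ is generated by $\het(Q)$ elements whose gradients are independent over $\kappa(Q)$, hence over $\kappa(\pp)$. These elements are part of a regular system of parameters of $R_\pp$. Therefore
\[
C:=R_\pp/QR_\pp
\]
is a regular local ring with residue field $\kappa(\pp)$, and the kernel $\pq$ of $R\lgw C$ is a prime ideal such that
\begin{equation}\label{eq:q}
Q\subset\pq\subset\pp,\qquad\het(\pq)=\het(Q).
\end{equation}
The derivations of $\mathcal D$ act on $C$ and preserve its maximal ideal $\pn$. Denote by $\bar\tau_j$ the image of $\wdt\tau_j$ in $C$. The $\bar\tau_j$ are annihilated by $\mathcal D$ because of \eqref{eq:invariance}, and they generate $\pn$ by step (3). After renumbering them, we may assume that $\bar\tau'=(\bar\tau_1,\ldots,\bar\tau_c)$ is a regular system of parameters of $C$, where $c=\dim C$.

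Let $g\in\pn^k$ be annihilated by $\mathcal D$, and write $g=\sum_{|\alpha|=k}g_\alpha(\bar\tau')^\alpha$ with $g_\alpha\in C$. For $\partial\in\mathcal D$, we get $\sum_\alpha\partial(g_\alpha)(\bar\tau')^\alpha=0$. The monomials $(\bar\tau')^\alpha$ form a basis of $\pn^k/\pn^{k+1}$, so $\partial(g_\alpha)\in\pn$. By step (3), the residue of $g_\alpha$ is a complex number $\lambda_\alpha$. Thus $g-\sum_\alpha\lambda_\alpha(\bar\tau')^\alpha$ belongs to $\pn^{k+1}$, and it is again annihilated by $\mathcal D$.

We iterate this construction, starting from $g=\bar\tau_j$ with $j>c$. We obtain a formal series $\theta_j$ in $c$ variables, with complex coefficients and no constant term, such that $\bar\tau_j-(\pi_k\theta_j)(\bar\tau')\in\pn^{k+1}$ for every $k$, where $\pi_k$ is the truncation at degree $k$. Since the $\wdt\tau_i$ belong to $(\w)\Lambda\lb\w\rb$, we can define
\[
E_j:=\wdt\tau_j-\theta_j(\wdt\tau_1,\ldots,\wdt\tau_c)\ \in\ \Lambda\lb\w\rb,\qquad c<j\leq\nu.
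\]
Replacing $\theta_j$ by $\pi_k\theta_j$ changes $E_j$ by an element of $(\wdt\tau_1,\ldots,\wdt\tau_c)^{k+1}R$. So the image of $E_j$ in $C$ belongs to $\bigcap_k\pn^{k+1}=(0)$, that is, $E_j\in\pq$.

\medskip
\noindent
$(5)$ \emph{Conclusion.} The ideal $\pb:=(\wdt I,E_{c+1},\ldots,E_\nu)R$ is Eisenstein and is contained in $\pq$. We have $\pb+(\wdt\tau_1,\ldots,\wdt\tau_c)R=\pa$. By step (3), the maximal ideal of $R_\pp/\pb R_\pp$ is generated by $c$ elements, so that
\[
\dim R_\pp/\pb R_\pp\leq c=\dim R_\pp/\pq R_\pp.
\]
Hence $\pq$ is a minimal prime of $\pb$. By \eqref{eq:q}, we have $\pq\cap S=Q$ and $\het(\pq)=\het(Q)$. Proposition \ref{prop:elimination} now shows that
\[
\pq\cap\KK\lb\x\rb=Q\cap\KK\lb\x\rb=\pp\cap\KK\lb\x\rb
\]
is an Eisenstein ideal. This proves Theorem \ref{thm:red}, and with it Theorem \ref{thm:main}. \qed

\section{Modules of relations}\label{sec:Modules}

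The goal of this Section is to prove Theorem \ref{thm:modules}. By Proposition \ref{prop:criterion} and Remark \ref{rk:adapted}, it is enough to establish:

\begin{theorem}\label{thm:red-modules}
Let $\sigma$ be adapted to a Noetherian chain $f$, and suppose that $\phi$, $A$ and $B$ have entries in $\CC[z,f]$. Then $\RR_\sigma$ is Eisenstein.
\end{theorem}

We keep these hypotheses throughout the Section.

\subsection{Linear relations modulo an N-prime}

\begin{lemma}\label{lem:linear}
Let $\pp_0$ be an N-prime and let $g_1,\ldots,g_e\in\CC[z,f]$. Then
\[
\mathcal E:=\Bigl\{G\in\KK\lb\x\rb^e\mid\sum_j(g_j)_\sigma\,\phi^*_\sigma(G_j)\in\pp_0\Bigr\}
\]
is an Eisenstein module.
\end{lemma}

\begin{proof}
We add a variable $v$ to the source, see Remark \ref{rk:adapted}(2), and consider the map
\[
\Phi(z,v)=(\phi(z),vg_1(z),\ldots,vg_e(z)).
\]
The ideal $\pp_0\KK\lb\z,v\rb$ is an N-prime for $(\sigma,0)$. By Theorem \ref{thm:red}, its preimage $P\subset\KK\lb\x,\vb\rb$ under $\Phi^*_{(\sigma,0)}$ is Eisenstein, where $\vb$ has $e$ entries. Write a series $H\in\KK\lb\x,\vb\rb$ as $\sum_kH_k$, with $H_k$ homogeneous of degree $k$ in $\vb$. Comparing powers of $v$, we see that $H\in P$ if and only if $H_k\in P$ for all $k$. We also see that $G\mapsto\sum_jG_j\vb_j$ identifies $\mathcal E$ with the part of degree one of $P$. If the $H^{(i)}$ are Eisenstein generators of $P$, this part is generated over $\KK\lb\x\rb$ by the $H^{(i)}_1$ and the $\vb_jH^{(i)}_0$, which are Eisenstein.
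\end{proof}

\subsection{Testing membership on jets}

For a vector $V$ of series in $\z$, we denote by $j^kV$ the vector $(\partial^\alpha V/\alpha!)_{|\alpha|\leq k}$. We identify it with $V(\z+\ub)$ modulo $(\ub)^{k+1}$, and we use the same notation for series in $\x$. By the Leibniz and chain rules, there are matrices $A^{[k]}$ and $B^{[k]}$, with entries in $\CC[z,f]$, such that
\begin{equation}\label{eq:jets}
j^k\bigl(A_\sigma\cdot\phi^*_\sigma(G)\bigr)=A^{[k]}_\sigma\cdot\phi^*_\sigma(j^kG),\qquad j^k(B_\sigma\cdot H)=B^{[k]}_\sigma\cdot j^kH.
\end{equation}
Here $B^{[k]}_\sigma$ is the matrix of multiplication by $B_\sigma(\z+\ub)$ modulo $(\ub)^{k+1}$. The next Lemma is a version of the classical description of a submodule by differential operators, due to Ehrenpreis and Palamodov, cf. \cite{Pal}. We need the operators to have coefficients in $\CC[z,f]$.

\begin{lemma}\label{lem:jets}
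There are $k\in\N$, finitely many N-primes $\pp_i$ and row vectors $L_i$ with entries in $\CC[z,f]$ such that, for every $V\in\KK\lb\z\rb^p$,
\[
V\in\Ima B_\sigma\iff\forall i,\ (L_i)_\sigma\cdot j^kV\in\pp_i.
\]
\end{lemma}

\begin{proof}
Set $\mathcal M=\KK\lb\z\rb^p/\Ima B_\sigma$, and let $\pr$ be an associated prime of $\mathcal M$. Consider the local homomorphism
\[
\KK\lb\z\rb_\pr\lgw\kappa(\pr)\lb\ub\rb,\qquad g\longmapsto g(\z+\ub),
\]
where the coefficients are reduced modulo $\pr$. By the Jacobian criterion, it sends a regular system of parameters to series with independent linear parts, hence to a regular sequence. By the local flatness criterion \cite[Theorem 22.3]{Mat}, it is faithfully flat. Thus $\mathcal M_\pr$ embeds in $\mathcal M':=\mathcal M_\pr\otimes\kappa(\pr)\lb\ub\rb$. By Krull's Theorem, the kernels $\mathcal M_{\pr,k}$ of the maps $\mathcal M_\pr\lgw\mathcal M'/(\ub)^{k+1}\mathcal M'$ form a decreasing sequence with zero intersection. The socle of $\mathcal M_\pr$ has finite length, so it meets $\mathcal M_{\pr,k}$ trivially for $k$ large. We fix one $k$ which works for all associated primes.

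The elements of $\mathcal M$ whose image belongs to $\mathcal M_{\pr,k}$ for every associated prime $\pr$ form a submodule. If it were nonzero, it would contain an element whose annihilator is one of the $\pr$, and this would give a nonzero element of the socle of $\mathcal M_\pr$ lying in $\mathcal M_{\pr,k}$. So this submodule is zero. In other words, $V\in\Ima B_\sigma$ as soon as, for every $\pr$, the vector $j^kV$ belongs to the span over $\kappa(\pr)$ of the columns of $B^{[k]}_\sigma$.

For each $\pr$, let $e$ be the rank of $B^{[k]}_\sigma$ modulo $\pr$. Choose a minimal prime $\pp\subset\pr$ of the ideal generated by the minors of order $e+1$ of $B^{[k]}_\sigma$. It is an N-prime. The minors of order $e+1$ of the augmented matrix $[\,B^{[k]}_\sigma\mid j^kV\,]$ which involve the last column have the form $L_\sigma\cdot j^kV$, where $L$ has entries in $\CC[z,f]$. If $V\in\Ima B_\sigma$, they belong to $\pp$ by \eqref{eq:jets}. Conversely, if they belong to $\pp$, they vanish modulo $\pr$, and $j^kV$ lies in the above span. The pairs $(\pp,L)$ obtained in this way satisfy the Lemma.
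\end{proof}

\subsection{Proof of Theorem \ref{thm:red-modules}}

Let $k$ be given by Lemma \ref{lem:jets}. Consider the ring $\mathcal J:=\KK\lb\x\rb[\vb]/(\vb)^{k+1}$, where $\vb$ has $n$ entries. It is a free $\KK\lb\x\rb$-module with basis $(\vb^\beta)_{|\beta|\leq k}$, and $j^kG=G(\x+\vb)\in\mathcal J^q$. We apply Lemma \ref{lem:linear} to the N-primes $\pp_i$ and the rows $L_iA^{[k]}$, and intersect the resulting modules. By \eqref{eq:jets} and Lemma \ref{lem:jets}, we obtain an Eisenstein $\KK\lb\x\rb$-submodule $\mathcal E\subset\mathcal J^q$ such that
\[
\RR_\sigma=\{G\in\KK\lb\x\rb^q\mid G(\x+\vb)\in\mathcal E\}.
\]
Set $\mathcal E':=\{H\in\mathcal J^q\mid\vb^\beta H\in\mathcal E\text{ for all }|\beta|\leq k\}$. This is a $\mathcal J$-module contained in $\mathcal E$, and it is Eisenstein by Remark \ref{rk:flat}. If $G\in\RR_\sigma$, then $\x^\beta G\in\RR_\sigma$, so $(\x+\vb)^\beta G(\x+\vb)\in\mathcal E$ for every $\beta$. Writing $\vb=(\x+\vb)-\x$, we deduce that $G(\x+\vb)\in\mathcal E'$. Hence $\mathcal E$ may be replaced by $\mathcal E'$ in the above description of $\RR_\sigma$.

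Finally, the automorphism $\iota:H(\x,\vb)\mapsto H(\x-\vb,\vb)$ of the ring $\mathcal J$ preserves the elements with Eisenstein coordinates, because $\KK\nl\x\nr$ is closed under differentiation. So $\iota(\mathcal E')$ is generated by Eisenstein vectors over $\mathcal J$, and therefore over $\KK\lb\x\rb$. By Remark \ref{rk:flat},
\[
\RR_\sigma=\iota(\mathcal E')\cap\KK\lb\x\rb^q
\]
is Eisenstein. This proves Theorem \ref{thm:red-modules}, and with it Theorem \ref{thm:modules}. \qed

\section{On semicoherence in families}\label{sec:Families}

Most finiteness properties of an o-minimal structure hold uniformly in definable families. We finish by observing that Theorem \ref{thm:main} does not. By that Theorem and \cite[Theorem 1.13]{BM98}, the rings $\R\lb x-b\rb/\FF_b(X)$ have only finitely many Hilbert--Samuel functions when $b$ runs over a compact restricted sub-Pfaffian set $X$. Now consider the restricted sub-Pfaffian family
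\[
X_\lambda:=\{(u,ue^v,ue^{\lambda v})\mid u,v\in[-1,1]\}\subset\R^3,\qquad\lambda\in[1,2].
\]
Each $X_\lambda$ is a union of segments through the origin. So a series belongs to $\FF_0(X_\lambda)$ if and only if each of its homogeneous parts $G_k$ satisfies $G_k(1,e^v,e^{\lambda v})\equiv0$. If $\lambda$ is irrational, the functions $e^{(i+j\lambda)v}$ are linearly independent, and $\FF_0(X_\lambda)=(0)$. If $\lambda=p/q$ in lowest terms, then
\[
\FF_0(X_\lambda)=(x_2^p-x_1^{p-q}x_3^q).
\]
Infinitely many Hilbert--Samuel functions occur, and the set of $\lambda$ with $\FF_0(X_\lambda)\neq(0)$ is $\Q\cap[1,2]$, which is not definable in any o-minimal structure. Nevertheless, the total space $\bigcup_\lambda\{\lambda\}\times X_\lambda\subset\R^4$ is semicoherent by Theorem \ref{thm:main}.

\begin{remark}
Our proof gives no explicit bound for the integer $l$ in \eqref{eq:Chevalley}. For regular maps, $l$ may be taken linear in $k$ \cite{ABM}. Such a bound is impossible for general Noetherian maps: by a Theorem of Izumi \cite{Iz}, a linear bound at a point implies regularity, which fails for Osgood's map.
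\end{remark}

\end{document}
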